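\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools,mathrsfs,slashed}
\usepackage[a4paper, margin=1in, includeheadfoot]{geometry}
\usepackage{hyperref}

\newcommand{\ad}{\mathrm{ad}\,}
\newcommand{\YM}{\mathcal{YM}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\dvol}{\,d\mathrm{vol}}
\newcommand{\step}[1]{\par\smallskip\noindent\textsc{Step #1}.\enspace\ignorespaces}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\title[Non-minimal Yang--Mills fields for generic metrics]{Infinitely many non-minimal Yang--Mills fields for generic metrics on indefinite four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
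\subjclass[2020]{58E15, 53C07}
\keywords{Yang--Mills functional, generalized Seiberg--Witten functional, non-minimal critical points, Weyl law, generic metrics}

\begin{document}
\begin{abstract}
  We prove that, for a generic Riemannian metric on a closed oriented four-manifold with indefinite intersection form, there are infinitely many Yang--Mills connections with holonomy $\SU(2)$ that are neither self-dual nor anti-self-dual. In particular, the non-abelian generalized Seiberg--Witten functionals have infinitely many irreducible critical points that do not solve the first-order equations. The proof compares two dependences on the metric: that of the critical values, and that of the Morse indices of large abelian solutions, which obey a Weyl law.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

The first-order equations of four-dimensional gauge theory describe absolute minimizers of an energy. For the Seiberg--Witten and Kapustin--Witten equations, Ai, Jiang and Jost \cite{AJJ} put these energies in the common form
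\begin{equation}\label{eq:GSW}
  \mathcal{GSW}(A,\sigma)=\int_M\Bigl(|F_A|^2+|\nabla_A\sigma|^2+\langle\sigma,\mathfrak{R}_M(\sigma)\rangle+\frac14|\tau(\sigma)|^2\Bigr)\dvol .
\end{equation}
Here $A$ is a connection on a principal $G/\Z_2$-bundle, $\sigma$ is a section of a Dirac bundle, $\tau$ is a quadratic map, and $\mathfrak R_M$ is a curvature term. The first-order equations are $\slashed D_A\sigma=0$ and $F_A=\frac12\tau(\sigma)$, possibly with $F_A^+$ in place of $F_A$.

They raise the problem of finding further critical points by saddle point arguments. Extending \cite{JPW}, they prove a Palais--Smale theorem for abelian $G$. For non-abelian $G$, the problem contains a classical one. If $\mathfrak R_M>0$, then every critical point has $\sigma=0$, and $(A,0)$ is critical exactly when $A$ is critical for the Yang--Mills functional
\[
  \YM_g(A)=\int_M|F_A|_g^2\dvol_g .
\]
So one has to ask whether a Riemannian four-manifold carries Yang--Mills connections other than the instantons and the abelian solutions given by Hodge theory.

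On the round $S^4$, such connections were found by Sibner, Sibner and Uhlenbeck \cite{SSU}. Further examples, on $S^4$, $\mathbb{CP}^2$, $S^2\times S^2$, $S^1\times S^3$ and other manifolds with group actions, are due to Sadun and Segert \cite{SS}, Bor \cite{Bor}, Parker \cite{Parker}, Wang \cite{Wang} and Gritsch \cite{Gritsch}. These constructions rely on symmetries of the metric. Without symmetry, the direct method produces minimizers \cite{Sedlacek,Yin}, and Taubes developed a framework for Morse theory \cite{Taubes88}. There are also gap theorems and obstructions to gluing \cite{BL,GKS,WY}. We know of no published result that gives infinitely many non-minimal, non-abelian $\SU(2)$ solutions for a generic metric on any four-manifold.

Our main result does this for all manifolds with indefinite intersection form. The space of metrics carries the $C^\infty$ topology.

\begin{thm}\label{thm:main}
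  Let $M$ be a closed, connected, oriented smooth four-manifold with $b^+(M)>0$ and $b^-(M)>0$. For a residual set of Riemannian metrics on $M$, there are infinitely many $\SU(2)$ Yang--Mills connections with pairwise distinct energies, each of which has holonomy group $\SU(2)$ and is neither self-dual nor anti-self-dual.
\end{thm}

There is no assumption on the fundamental group or on the curvature. The theorem applies to $S^2\times S^2$, $T^4$, the K3 surface, and every simply connected complex surface other than $\mathbb{CP}^2$. The infimum of $\YM_g$ on an $\SU(2)$-bundle is the topological bound $8\pi^2|c_2|$, as one sees by grafting small instantons \cite{Taubes82}. Hence none of these connections is a minimizer.

We prove a more general statement for $\SO(3)$-bundles. Call a Yang--Mills connection \emph{essential} if $F_A^+\not\equiv0$, $F_A^-\not\equiv0$, and its holonomy algebra is $\mathfrak{so}(3)$. For a real line bundle $\ell$ with its flat orthogonal connection, let $H^2(M;\ell)$ be the twisted de Rham cohomology, with its intersection form.

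\begin{thm}\label{thm:general}
  Let $M$ be a closed, connected, oriented smooth four-manifold, and let $\ell$ be a real line bundle such that $H^2(M;\ell)$ is indefinite. Let $w=w_2(\ell\oplus L)$, where $L$ is a real plane bundle with $\det L\cong\ell$. Then for every $n$ there is an open and dense set of metrics for which the essential Yang--Mills connections on $\SO(3)$-bundles with $w_2=w$ have at least $n$ different energies.
\end{thm}

Theorem~\ref{thm:main} is the case in which $\ell$ and $L$ are trivial. Twisting also covers some definite manifolds. If $b_1(M)=0$ and $\ell$ is non-trivial, then $H^2(M;\ell)$ has the signature of $M$ and rank at least $\chi(M)=b_2(M)+2$, so it is indefinite.

Return to \eqref{eq:GSW} with $G=\SU(2)$. The Kapustin--Witten functional is defined on every bundle, and a $\mathrm{spin}^G$-structure exists when $w_2(P)=w_2(M)$. Both $0$ and $w_2(M)$ have integral lifts, so we obtain the following.

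\begin{cor}\label{cor:GSW}
  Let $M$ be as in Theorem~\ref{thm:main}, with a generic metric, and let $G=\SU(2)$. As the bundle varies, the Kapustin--Witten functional has infinitely many critical points with irreducible connection that do not solve the first-order equations. The same holds for the functional \eqref{eq:GSW} of any spinor $G$-bundle, as the $\mathrm{spin}^G$-structure varies.
\end{cor}

The proof has three ingredients. The first is a Weyl law for the Morse index of an abelian solution with large cohomology class. Its negative modes are those of Nielsen and Olesen \cite{NO}, studied on flat tori by van Baal \cite{vanBaal}. We count them by the magnetic spectral asymptotics of Demailly \cite{Demailly} and Bismut \cite{Bismut}. The leading coefficients are functions of the metric, and we show that their differentials span an infinite-dimensional space.

A change of index forces a bifurcation, as in the work of Fadell and Rabinowitz \cite{FR}. This alone says nothing about generic metrics, because the bifurcating solutions might exist only on a hypersurface of metrics. The second ingredient is therefore a global argument, which allows for bubbling. Roughly, if all critical values are constant along a path of metrics, then the index of an abelian solution at an isolated level is constant to leading order.

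The third ingredient is a regularity theorem for critical values. If Theorem~\ref{thm:general} failed, then on a dense subset of some open set of metrics all critical values would be determined by finitely many $C^1$ functions. The Weyl coefficients would be constant on their common level sets, which contradicts the first ingredient.

The idea of playing a Weyl law against a countable set of critical values comes from the proof by Irie, Marques and Neves \cite{IMN} of Yau's conjecture on minimal hypersurfaces for generic metrics. Their Weyl law concerns min-max values, and its coefficient is determined by the volume. Ours concerns Morse indices, and its coefficients are conformally invariant.

\begin{rmk}
  We do not control the bundles on which the solutions live, beyond $w_2$, and we do not prove that their energies are unbounded. Simply connected definite manifolds are not covered. The critical points in Corollary~\ref{cor:GSW} have $\sigma=0$. This cannot be avoided in general, since $\mathfrak R_M>0$ is an open condition on the metric.
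\end{rmk}

Section~\ref{sec:setting} fixes the notation and states the results that we quote. Section~\ref{sec:index} treats the Weyl law, and Section~\ref{sec:regularity} the regularity of critical values. In Section~\ref{sec:compactness} we prove the compactness results and Theorem~\ref{thm:general}.

\section{The geometric settings}\label{sec:setting}

\subsection{Metrics and connections}
Let $\mathscr M$ be the space of smooth metrics on $M$. It is an open subset of the Fr\'echet space $\Gamma(S^2T^*M)$, hence a Baire space. We write $\|h\|$ for a fixed $C^1$ norm on symmetric tensors. We call a function $f$ on an open subset of $\mathscr M$ \emph{of class $C^1$} if it is continuous and has directional derivatives $df(g)(h)$ that are linear in $h$ and, for each $h$, continuous in $g$. Its restrictions to finite-dimensional affine subspaces are then $C^1$ in the usual sense.

For a principal $\SO(3)$-bundle $P$, let $\mathscr A$ be the space of $W^{3,2}$ connections and $\mathscr G$ the group of $W^{4,2}$ gauge transformations. Let $\mathscr G_0\subset\mathscr G$ consist of those equal to the identity at a base point. We use the norm $|X|^2=-\operatorname{tr}X^2$ on $\mathfrak{so}(3)=\mathfrak{su}(2)$, so that
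\[
  \|F_A^+\|_{L^2}^2-\|F_A^-\|_{L^2}^2=2\pi^2p_1(P).
\]
An \emph{instanton} is a connection with $F_A^+=0$ or $F_A^-=0$. Its energy is an integer multiple of $2\pi^2$.

The first variation with respect to the metric is
\begin{equation}\label{eq:stress}
  \mathcal T_{g,A}(h):=\frac{d}{du}\Big|_{u=0}\YM_{g+uh}(A)=\int_M\langle h,F_A^+\cdot F_A^-\rangle\dvol .
\end{equation}
Here the dot contracts the Lie algebra factors, and $\Lambda^+\otimes\Lambda^-$ is identified with the trace-free symmetric tensors by a fixed multiple of the standard isomorphism. Locally uniformly in $g$, and for small $h$,
\begin{equation}\label{eq:taylor}
  \begin{gathered}
  |\mathcal T_{g,A}(h)|\le C\|h\|\,\YM_g(A),\\
  |\YM_{g+h}(A)-\YM_g(A)-\mathcal T_{g,A}(h)|\le C\|h\|^2\,\YM_g(A).
  \end{gathered}
\end{equation}

\subsection{Abelian connections}
A connection $B$ is \emph{abelian} if it preserves an orthogonal splitting $\ad P=\ell\oplus L$, with $\ell$ of rank one. Every proper subalgebra of $\mathfrak{so}(3)$ has dimension at most one. Hence every Yang--Mills connection is essential, an instanton, or abelian.

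There are finitely many real line bundles $\ell$ up to isomorphism. Plane bundles $L$ with an isomorphism $\det L\cong\ell$ are classified by their twisted Euler class in $H^2(M;\Z_\ell)$, which reduces to $w_2(L)$. We call its image $c$ in $H^2(M;\ell)$ the \emph{class} of $B$. It is defined up to sign, lies in a lattice $\Lambda_\ell$, and satisfies $c^2=p_1(P)$.

Locally $L$ is a Hermitian line bundle with curvature $-2\pi i\omega$, where $\omega$ is a closed $\ell$-valued form representing $c$. For any $c\in H^2(M;\ell)$, let $\omega_c$ be the $g$-harmonic representative, and put
\[
  E_c(g):=2\pi^2\|\omega_c\|_{L^2}^2 .
\]
A connection preserving the splitting has energy at least $E_c(g)$. Equality is attained, and holds exactly for the Yang--Mills connections.

The form $\omega_c$ depends smoothly on $g$, and its variation is exact. So
\begin{equation}\label{eq:dE}
  dE_c(g)(h)=2\pi^2\int_M\langle h,\omega_c^+\otimes\omega_c^-\rangle\dvol .
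\end{equation}
Both $\omega_c^+$ and $\omega_c^-$ are harmonic. By strong unique continuation \cite{AKS}, each of them vanishes either identically or on a set of measure zero.

\begin{lem}\label{lem:separate}
  Let $c\in H^2(M;\ell)$ satisfy $\omega_c^+\not\equiv0$ and $\omega_c^-\not\equiv0$ at $g_0$. Then $dE_c(g_0)\ne0$. Suppose that $c'\in H^2(M;\ell')$ and that $E_c-E_{c'}$ equals a constant $s$ near $g_0$. Then $s=0$ and $\ell'\cong\ell$. If moreover $(c')^2=c^2$, then $c'=\pm c$.
\end{lem}
\begin{proof}
  The first assertion follows from \eqref{eq:dE}. For $g$ near $g_0$, the same formula gives $\omega_{c'}^+\otimes\omega_{c'}^-=\omega_c^+\otimes\omega_c^-$. On a ball where this tensor does not vanish,
  \[
    \omega_{c'}^+=\kappa\,\omega_c^+,\qquad \omega_{c'}^-=\kappa^{-1}\omega_c^-
  \]
  for some function $\kappa$. Then $d\kappa\wedge\omega_c^+=0$, so $\kappa$ is constant. By unique continuation, these identities hold on a connected finite cover trivializing $\ell$ and $\ell'$. Comparing the deck actions gives $\ell'\cong\ell$.

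  Put $x=\|\omega_c^+\|_{L^2}^2$ and $y=\|\omega_c^-\|_{L^2}^2$. Then $c^2=x-y$ and $(c')^2=\kappa^2x-\kappa^{-2}y$, so
  \[
    (E_c/2\pi^2)^2=(c^2)^2+4xy,\qquad (E_{c'}/2\pi^2)^2=((c')^2)^2+4xy .
  \]
  Thus $s(E_c+E_{c'})=E_c^2-E_{c'}^2$ is constant near $g_0$. If $s\neq0$, then $E_c$ is constant there, which is impossible. Finally, $\kappa^2x-\kappa^{-2}y$ is strictly increasing in $\kappa^2$, so $(c')^2=c^2$ forces $\kappa=\pm1$.
\end{proof}

Let $B$ be an abelian Yang--Mills connection. Write $a=a_0+a_1$ with $a_0\in\Omega^1(\ell)$ and $a_1\in\Omega^1(L)$. For small $a$, the second variation and Weitzenb\"ock formulas \cite{BL} give
\begin{equation}\label{eq:hessian}
  \YM_g(B+a)=E_c(g)+\|da_0\|_{L^2}^2+\langle J_Ba_1,a_1\rangle_{L^2}-\|d_B^*a_1\|_{L^2}^2+O(\|a\|_{W^{1,2}}^3).
\end{equation}
The Sobolev norm is defined by $B$, and
\[
  J_B=\nabla_B^*\nabla_B+\mathrm{Ric}+2\mathfrak F_B,\qquad (\mathfrak F_Ba)_\nu=\sum_\mu[F_{\mu\nu},a_\mu].
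\]
Let $m^-(B)$ be the number of negative eigenvalues of $J_B$ on $\Omega^1(L)$, and $m^+(B)$ the number of eigenvalues that are at most $1$. Both are counted with real multiplicity.

\subsection{Analytic tools}
We use the following known results.

\smallskip
\noindent\textbf{(A)} \emph{Uhlenbeck's theorems} \cite{UhlRem,UhlLp}. A connection of small energy on a ball has a Coulomb gauge in which its $W^{1,p}$ norm is bounded by $C\|F\|_{L^p}$, for $2\le p<4$. A sequence with curvature bounded in $L^p$, $p>2$, has a subsequence converging weakly in $W^{1,p}$ modulo gauge. A Yang--Mills connection of finite energy on a punctured ball extends smoothly after a gauge transformation. In particular, if $g_j\to g$ and $A_j$ is Yang--Mills for $g_j$ with $\sup|F_{A_j}|$ bounded, then a subsequence converges smoothly modulo gauge.

\smallskip
\noindent\textbf{(B)} \emph{The \L ojasiewicz--Simon inequality} \cite{Simon,Rade,FM}. If $A$ is a smooth Yang--Mills connection for $g$, there are $C$ and $\theta\in(0,1]$ such that
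\[
  |\YM_g(A')-\YM_g(A)|\le C\|d_{A'}^*F_{A'}\|_{L^2}^{1+\theta}
\]
for all $A'$ in a neighbourhood of $A$ in $\mathscr A$.

\smallskip
\noindent\textbf{(C)} \emph{The Yang--Mills flow} $\partial_tA=-d_A^*F_A$. For smooth initial data, it has a unique smooth solution for all $t\ge0$ \cite{Waldron}. The solution is gauge equivariant and depends continuously on the initial data in $W^{3,2}$ \cite{Rade,DW}. There is $\varepsilon_0>0$ with the following property \cite[Sect.~3]{Waldron}. Suppose that the energy on a small ball $B_\rho$ stays below $\varepsilon_0$ during $[t-\rho^2,t]$. Then, on $B_{\rho/2}$,
\[
  |\nabla^kF(t)|\le C_{k,\rho},\qquad |d^*F(t)|\le C_\rho\|d^*F\|_{L^2(B_\rho\times[t-\rho^2,t])}.
\]

\section{The Morse index of abelian connections}\label{sec:index}

\subsection{The Weyl law}
For distinct $x,y>0$, define
\begin{equation}\label{eq:Phi}
  \Phi(x,y):=|x^2-y^2|\cdot\#\bigl\{k\in\Z_{\ge0}:(2k+1)|x-y|<x+y\bigr\}.
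\end{equation}
This function is homogeneous of degree two and satisfies $0\le\Phi\le(x+y)^2$. It equals $|x^2-y^2|$ unless $\frac12<y/x<2$, and it jumps at $y/x=\frac12$. Let $\Sigma$ be the countable set consisting of $1$ and the numbers $(\frac{k}{k+1})^{\pm1}$, $k\ge1$.

\begin{prop}\label{prop:weyl}
  Let $g_j\to g$, and let $B_j$ be abelian Yang--Mills connections for $g_j$, with classes $c_j\in H^2(M;\ell)$ such that $c_j/j\to\zeta$. Let $\omega$ be the $g$-harmonic representative of $\zeta$. Suppose that $\omega^\pm\not\equiv0$ and that $|\omega^-|/|\omega^+|\notin\Sigma$ almost everywhere. Then
  \[
    \lim_{j\to\infty}\frac{m^-(B_j)}{j^2}=\lim_{j\to\infty}\frac{m^+(B_j)}{j^2}=\int_M\Phi(|\omega^+|,|\omega^-|)\dvol_g .
  \]
\end{prop}
\begin{proof}
  We use the heat equation method, as in \cite{Bismut}. At a point $x\in M$, the form $2\pi\omega$ has the normal form $\nu_1e^{12}\pm\nu_2e^{34}$, where
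  \[
    \nu_1=\sqrt2\,\pi\bigl(|\omega^+|+|\omega^-|\bigr),\qquad \nu_2=\sqrt2\,\pi\bigl||\omega^+|-|\omega^-|\bigr| .
  \]
  By hypothesis, $\nu_1>\nu_2>0$ almost everywhere.

  With respect to the metric $jg_j$, the operator $j^{-1}J_{B_j}$ is a connection Laplacian plus a uniformly bounded potential. Use normal coordinates and radial gauge at $x$. Since $\omega_{c_j}/j\to\omega$ smoothly, the coefficients converge in $C^\infty_{\mathrm{loc}}(\R^4)$ to those of $\nabla^*\nabla+V$. Here $\nabla$ has the constant curvature $-2\pi i\omega(x)$, and $V$ is a constant Hermitian matrix on $\mathbb C^4$ with eigenvalues $\pm2\nu_1,\pm2\nu_2$.

  By Kato's inequality, the heat kernel of $j^{-1}J_{B_j}$ is dominated by $e^{Ct}$ times the scalar heat kernel of $jg_j$. The latter has Gaussian bounds on bounded time intervals, uniformly in $j$. By parabolic estimates and uniqueness of bounded solutions, the kernels converge locally uniformly for $t>0$ to the kernel of the limiting operator.

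  The magnetic Laplacian on $\R^2$ with field $\nu>0$ has heat kernel $\frac{\nu}{2\pi}\sum_{k\ge0}e^{-t(2k+1)\nu}$ on the diagonal. Take the real trace, and use $\dvol_{jg_j}=j^2\dvol_{g_j}$ and dominated convergence. For every $t>0$ we obtain
  \[
    j^{-2}\operatorname{Tr}e^{-tJ_{B_j}/j}\longrightarrow
    \int_M\frac{\nu_1\nu_2}{2\pi^2}\sum_{k_1,k_2\ge0}\ \sum_{v\in\{\pm2\nu_1,\pm2\nu_2\}}e^{-t\left((2k_1+1)\nu_1+(2k_2+1)\nu_2+v\right)}\dvol_g .
  \]
  The normalized counting measures of the operators $j^{-1}J_{B_j}$ are supported in a fixed half-line. By the continuity theorem for Laplace transforms, they converge vaguely to the measure whose transform is the right-hand side.

  Since $\nu_1>\nu_2$, a level $(2k_1+1)\nu_1+(2k_2+1)\nu_2+v$ can be non-positive only if $k_1=0$ and $v=-2\nu_1$. It then equals $(2k_2+1)\nu_2-\nu_1$, which is non-zero almost everywhere by hypothesis. So the limit measure has no atom at $0$. Since $\nu_1\nu_2=2\pi^2\bigl||\omega^+|^2-|\omega^-|^2\bigr|$, its mass on $(-\infty,0)$ is the asserted integral. This gives both limits.
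\end{proof}

\subsection{Dependence on the metric}
From now on, $\ell$ is the line bundle of Theorem~\ref{thm:general}. Fix a non-zero class $\xi\in H^2(M;\ell)$ with $\xi^2=0$, and write $\omega=\omega_\xi$. For every metric, $\omega^+$ and $\omega^-$ have the same non-zero $L^2$ norm. For $\chi\in C_c^\infty(0,\infty)$, put
\[
  f_\chi(x,y):=\int_0^\infty\chi(\lambda)\Phi(x,\lambda y)\,d\lambda,\qquad
  \mathcal W_\chi(g):=\int_Mf_\chi(|\omega^+|,|\omega^-|)\dvol_g .
\]
The function $f_\chi$ is homogeneous of degree two. It is smooth for $x,y>0$, as the substitution $\lambda y=\lambda'x$ shows. Near each axis it is a linear combination of $x^2$ and $y^2$. So $f_\chi(|\omega^+|,|\omega^-|)$ is a $C^1$ function of the two-form $\omega$ and the metric, and $\mathcal W_\chi$ is of class $C^1$.

\begin{prop}\label{prop:independent}
  For $g$ in an open and dense subset of $\mathscr M$, the differentials $d\mathcal W_\chi(g)$, $\chi\in C_c^\infty(0,\infty)$, span an infinite-dimensional space.
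\end{prop}
\begin{proof}
  Let $D$ be a ball on which $\omega^+$ and $\omega^-$ do not vanish, and trivialize $\ell$ over $D$. Define a volume form $\mu$, a function $r$, and an endomorphism $U$ of $T^*D$ by
  \[
    \mu=-\omega^-\wedge\omega^-,\qquad r\mu=\omega^+\wedge\omega^+,\qquad \vartheta\wedge\omega^+=U\vartheta\wedge\omega^- .
  \]
  Then $r=|\omega^+|^2/|\omega^-|^2$. In a frame in which $\omega^\pm$ are multiples of $e^{12}\pm e^{34}$, one sees that $U$ has the eigenvalues $\pm\sqrt r$, each with multiplicity two.

  \step{1} \emph{A family of local deformations.}
  Given a compactly supported two-form $\beta$ on $D$, define a one-form $\alpha$ by $\omega^-\wedge\alpha=d\beta$. Put $\omega_u^+=\omega^++u\,d\alpha$. Then $\omega_u^+\wedge\omega^-=0$.

  For small $u$, the form $\omega_u^+$ and the orthogonal complement of $\omega^+$ in $\Lambda^+$ span a three-plane on which the wedge product is positive definite. Let $g_u$ be the metric with this bundle of self-dual forms and with the volume form of $g$. It depends smoothly on $u$ and equals $g$ outside the support of $\beta$. The form $\omega^-$ is wedge-orthogonal to the three-plane, so it remains anti-self-dual. Therefore $\omega_u^++\omega^-$ is the $g_u$-harmonic representative of $\xi$. The form $\mu$ is unchanged, and
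  \begin{equation}\label{eq:ru}
    r_u\,\mu=r\mu+2u\,\omega^+\wedge d\alpha+u^2\,d\alpha\wedge d\alpha .
  \end{equation}

  \step{2} \emph{For an open and dense set of metrics, $dr\wedge U dr\ne0$ at some point.}
  The condition is open. To prove density, pick $x\in D$ and a function $z$ with $z(x)=0$ and $dz\wedge Udz\neq0$ at $x$. Choose a closed two-form $\beta_0$ with $2\,Udz\wedge dz\wedge\beta_0=\mu$ at $x$, and let $\beta=\frac16z^3\beta_0$ near $x$.

  Then $\alpha=\frac12z^2\alpha_0$, where $\omega^-\wedge\alpha_0=dz\wedge\beta_0$. So $d\alpha=z\,dz\wedge\alpha_0+O(z^2)$, and
  \[
    \omega^+\wedge d\alpha=z\,Udz\wedge dz\wedge\beta_0+O(z^2).
  \]
  At $x$ we thus have $U_u=U$ and, by \eqref{eq:ru}, $dr_u=dr+u\,dz$. Hence $dr_u\wedge U_udr_u$ at $x$ is a quadratic polynomial in $u$ with non-zero leading coefficient. It is non-zero for small $u\neq0$.

  \step{3} \emph{The differentials.}
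  Let $g$ satisfy the condition of Step 2, and choose $D$ so that $dr\wedge Udr\neq0$ throughout. Put $\varphi_\chi(r)=f_\chi(\sqrt r,1)$. On $D$, the integrand of $\mathcal W_\chi$ is $\varphi_\chi(r)\mu$. By \eqref{eq:ru} and two integrations by parts,
  \begin{align*}
    \frac{d}{du}\Big|_{u=0}\mathcal W_\chi(g_u)&=2\int_D\varphi_\chi'(r)\,\omega^+\wedge d\alpha
    =-2\int_D\varphi_\chi''(r)\,Udr\wedge d\beta\\
    &=-2\int_D\Bigl(\varphi_\chi'''(r)\,dr\wedge Udr+\varphi_\chi''(r)\,d(Udr)\Bigr)\wedge\beta .
  \end{align*}

  Suppose that the $d\mathcal W_\chi(g)$ span a finite-dimensional space. Since $\beta$ is arbitrary, so do the two-forms in parentheses. Take their components along $dr\wedge Udr$, and restrict to an arc in $D$ parametrized by $r$ in an open interval $I$. We find a smooth function $p$ on $I$, independent of $\chi$, such that the functions $\varphi_\chi'''+p\,\varphi_\chi''$ span a finite-dimensional space. Hence the restrictions $\varphi_\chi|_I$ lie in a finite-dimensional space of smooth functions. This space is closed in $L^1_{\mathrm{loc}}(I)$.

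  Choose $\lambda$ with $4\lambda^2\in I$, and let $\chi$ run through an approximate identity at $\lambda$. Then $\varphi_\chi$ converges in $L^1_{\mathrm{loc}}(I)$ to $\Phi(\sqrt r,\lambda)$. This function jumps at $r=4\lambda^2$, a contradiction.
\end{proof}

\section{Regularity of critical values}\label{sec:regularity}

Fix $w$ as in Theorem~\ref{thm:general}. Let $\mathcal E(g)$ be the set of energies of essential $g$-Yang--Mills connections on bundles with $w_2=w$. These connections may be degenerate, so the implicit function theorem does not apply to them. We use the Baire category theorem instead. The first lemma is a version of Fort's theorem \cite{Fort}.

\begin{lem}\label{lem:persist}
  There is a dense $G_\delta$ set $\mathscr R\subset\mathscr M$ with the following property. If $A$ is a Yang--Mills connection for $g\in\mathscr R$, then every neighbourhood of $A$ in $\mathscr A$ contains a Yang--Mills connection for each metric sufficiently close to $g$.
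\end{lem}
\begin{proof}
  The disjoint union of the spaces $\mathscr A/\mathscr G$, over all bundles, is separable and metrizable. Fix a countable base for its topology. Let $C$ be the closure of a member of this base, and let $k\in\mathbb N$. Define $\mathscr C(C,k)$ to be the set of metrics that have a Yang--Mills connection in $C$ with $\sup|F|\le k$. By (A), this set is closed, so its boundary is nowhere dense. Let $\mathscr R$ be the complement of all these boundaries.

  Given $g\in\mathscr R$, $A$, and a neighbourhood of $[A]$, choose $C$ inside the neighbourhood with $[A]\in C$, and choose $k\geq\sup|F_A|$. Then $g\in\mathscr C(C,k)$, so $g$ is an interior point of this set.
\end{proof}

Being essential is an open condition on the pair $(g,A)$. For the holonomy algebra, this follows from the Ambrose--Singer theorem: it is $\mathfrak{so}(3)$ exactly when two values of the curvature, transported along suitable paths to the base point, fail to commute.

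\begin{prop}\label{prop:C1}
  Suppose that the interior of $\{g:\#\mathcal E(g)\ge n\}$ is not dense in $\mathscr M$. Then there are a non-empty open set $\mathscr U\subset\mathscr M$, a dense subset $\mathscr D\subset\mathscr U$, and functions $e_1,\dots,e_q$ of class $C^1$ on $\mathscr U$, with $0\le q<n$, such that
  \[
    \mathcal E(g)=\{e_1(g),\dots,e_q(g)\}\qquad\text{for all }g\in\mathscr D .
  \]
\end{prop}
\begin{proof}
  Let $\mathscr U$ be a non-empty open set disjoint from that interior. We shall shrink $\mathscr U$ finitely many times, always putting $\mathscr D=\mathscr U\cap\mathscr R$. This is a Baire space.

  \step{1} \emph{Continuity.}
  By Lemma~\ref{lem:persist}, any finite subset of $\mathcal E(g)$, for $g\in\mathscr D$, persists with small changes for all nearby metrics. Hence $\#\mathcal E<n$ on $\mathscr D$. Shrink $\mathscr U$ around a point of $\mathscr D$ where $\#\mathcal E$ takes its largest value $q$. Then $\mathcal E=\{e_1<\dots<e_q\}$ on $\mathscr D$.

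  By Lemma~\ref{lem:persist} again, each $e_i$ is continuous on $\mathscr D$. Moreover, if $A$ is essential for $g\in\mathscr D$ with energy $e_i(g)$, then as $g'\to g$ in $\mathscr D$ there are essential connections $A'\to A$ for $g'$ with energy $e_i(g')$. Fix $i$, write $e=e_i$, and shrink $\mathscr U$ so that $e$ is bounded and \eqref{eq:taylor} holds uniformly.

  \step{2} \emph{A pointwise expansion.}
  Let $g,g',A,A'$ be as in Step 1. Since $d_{A'}(*_{g'}F_{A'})=0$, we have $\|d_{A'}(*_gF_{A'})\|_{L^2}\le C\|g-g'\|$. So (B) gives
  \[
    |\YM_g(A')-e(g)|\le C\|g-g'\|^{1+\theta}.
  \]
  Together with \eqref{eq:taylor}, this yields
  \begin{equation}\label{eq:pointwise}
    |e(g)-e(g')-\mathcal T_{g',A'}(g-g')|\le C\|g-g'\|^{1+\theta},
  \end{equation}
  where $C$ and $\theta$ depend on $g$ and $A$.

  As $g'\to g$, the densities defining $\mathcal T_{g',A'}$ converge uniformly to that of $\mathcal T_{g,A}$. Since $\mathscr D$ is dense, we may take $g'=g+uh+o(u)$ for any $h$. Then \eqref{eq:pointwise} shows that $(e(g')-e(g))/u\to\mathcal T_{g,A}(h)$. Hence $\mathcal T_{g,A}$ is the same for all essential $A$ of energy $e(g)$. We denote it by $\mathcal T_g$.

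  \step{3} \emph{Uniformity.}
  Fix a distance function inducing the topology of $\mathscr M$. Let $\mathscr D_k$ be the set of $g\in\mathscr D$ such that
  \begin{equation}\label{eq:uniform}
    |e(g)-e(g')-\mathcal T_{g'}(g-g')|\le k\|g-g'\|^{1+1/k}
  \end{equation}
  for all $g'\in\mathscr D$ at distance less than $1/k$ from $g$. These sets are closed in $\mathscr D$, and by Step 2 they cover it. So one of them has non-empty interior in $\mathscr D$. After shrinking $\mathscr U$, we have \eqref{eq:uniform} with a fixed $k$ for all $g,g'\in\mathscr D$. In particular, $e$ extends continuously to $\mathscr U$.

  Apply \eqref{eq:uniform} to the pairs $(g'',g)$, $(g'',g')$ and $(g,g')$. This gives
  \[
    |(\mathcal T_g-\mathcal T_{g'})(g''-g)|\le C\bigl(\|g''-g\|+\|g-g'\|\bigr)^{1+1/k}
  \]
  for $g,g',g''\in\mathscr D$, and by density for all $g''\in\mathscr U$. Fix $h$, and let $g,g'$ be close to any given point of $\mathscr U$. Taking $g''=g+\|g-g'\|\,h$, we find
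  \[
    |\mathcal T_g(h)-\mathcal T_{g'}(h)|\le C_h\|g-g'\|^{1/k}.
  \]
  So $g\mapsto\mathcal T_g(h)$ extends continuously to $\mathscr U$, and \eqref{eq:uniform} holds on all of $\mathscr U$. Hence $e$ is of class $C^1$ with $de(g)=\mathcal T_g$. Repeat the argument for each $i$.
\end{proof}

\section{Compactness and existence theorems}\label{sec:compactness}

\subsection{Palais--Smale sequences}
A \emph{Palais--Smale sequence at level $E$} is a sequence of smooth connections on a fixed bundle $P$ with $\YM_g(A_j)\to E$ and $\|d_{A_j}^*F_{A_j}\|_{L^2}\to0$. The next lemma is the usual energy identity; compare \cite{Taubes88,Riviere}. We give the two estimates on which it rests.

\begin{lem}\label{lem:PS}
  For every Palais--Smale sequence at level $E$, there is a Yang--Mills connection $A_\infty$ on a bundle $P'$ with $w_2(P')=w_2(P)$ such that
  \[
    E=\YM_g(A_\infty)+s .
  \]
  Here $s$ is a finite sum of energies of non-flat Yang--Mills connections on the round $S^4$. If $s=0$, then $P'\cong P$, and a subsequence converges to $A_\infty$ strongly in $W^{1,2}$ modulo gauge.
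\end{lem}
\begin{proof}
  Let $\mathfrak R$ be the Riemannian term in the Weitzenb\"ock formula for two-forms. For any connection and any cut-off function $\psi$, that formula and the Bianchi identity give
  \begin{multline}\label{eq:weitz}
    \int|\nabla_A(\psi F)|^2+\langle\mathfrak R(\psi F),\psi F\rangle\\
    \le C\int\bigl(|d\psi|^2|F|^2+\psi^2|d_A^*F|^2+\psi^2|F|^3\bigr).
  \end{multline}

  \step{1} \emph{Small energy.}
  On a ball with energy below a fixed $\varepsilon>0$, the cubic term is absorbed by the Kato and Sobolev inequalities. So $F$ is bounded in $L^4$ and $\nabla_AF$ in $L^2$ on smaller balls. By (A) and elliptic estimates, the $A_j$ are bounded in $W^{2,2}$ in Coulomb gauge there.

  Thus, away from finitely many points where energy concentrates, a subsequence converges weakly in $W^{2,2}$ and strongly in $W^{1,2}$ modulo gauge. The limit is Yang--Mills and extends over these points by (A). The bundles $P$ and $P'$ are isomorphic outside small balls, so they have the same $w_2$. If there is no concentration point, then $P'\cong P$ and the convergence is global.

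  Blowing up decreases $\|d_A^*F\|_{L^2}$, so the same argument applies after rescaling. Each limit extends to a Yang--Mills connection on $S^4$. On $S^4$ we have $\mathfrak R=4$, and \eqref{eq:weitz} with $\psi=1$ gives a positive lower bound for the energy of a non-flat solution. The standard bubble-tree induction therefore terminates, with at least one non-flat bubble at each concentration point. It accounts for all the energy except that of finitely many necks $\{\rho_1<\rho<\rho_2\}$, where $\rho$ is the distance from a point. On the necks, the energy of every dyadic annulus is arbitrarily small.

  \step{2} \emph{The necks.}
  Use \eqref{eq:weitz} on a neck with the metric $\rho^{-2}g$. For small $\rho_2$, this metric is close to that of the cylinder $\R\times S^3$, for which $\mathfrak R=2$. So we may assume $\mathfrak R\ge1$. The cubic term is absorbed by applying the Sobolev inequality on pieces of unit length. Let $\psi$ equal $1$ except on the two pieces at the ends. By conformal invariance,
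  \[
    \int_{\mathrm{neck}}|F|^2\le C\int_{\mathrm{ends}}|F|^2+C\rho_2^2\,\|d_A^*F\|_{L^2(M,g)}^2 .
  \]
  So the necks carry no energy in the limit.
\end{proof}

Let $\mathcal S\subset[0,\infty)$ be the additive monoid generated by $2\pi^2$ and the energies of the Yang--Mills connections on $\SO(3)$-bundles over the round $S^4$.

\begin{cor}\label{cor:S}
  The set $\mathcal S$ is countable and closed, and $0$ is an isolated point of it.
\end{cor}
\begin{proof}
  By (B), the energy is locally constant on the space of Yang--Mills connections on $S^4$. This space is separable, so $\mathcal S$ is countable. The non-zero generators are bounded below, so $0$ is isolated, and a bounded sum has a bounded number of non-zero terms. By Lemma~\ref{lem:PS}, a limit of generators belongs to $\mathcal S$. Hence $\mathcal S$ is closed.
\end{proof}

\subsection{Comparison of indices}
Fix $P$ with a splitting $\ad P=\ell\oplus L$ of class $c\ne0$. Let $K(g)$ be the set of all abelian $g$-Yang--Mills connections on $P$ with line bundle isomorphic to $\ell$ and class $\pm c$. They have energy $E_c(g)$.

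Yang--Mills connections preserving the same splitting differ by closed $\ell$-valued one-forms, and there are finitely many splittings of class $\pm c$ up to gauge. So $K(g)/\mathscr G$ is a finite union of finite quotients of tori of dimension $b:=\dim H^1(M;\ell)$. Likewise, $K(g)/\mathscr G_0$ is a compact submanifold of $\mathscr A/\mathscr G_0$ of dimension at most $b+3$.

Given $E$ and $\delta>0$, call a metric $g$ \emph{isolating} if the following two conditions hold.
\begin{enumerate}
  \item $|E_c(g)-E|<\delta$.
  \item Every Palais--Smale sequence on $P$ at a level in $[E-3\delta,E+3\delta]$ has a subsequence converging strongly in $W^{1,2}$, modulo gauge, to a point of $K(g)$.
\end{enumerate}

\begin{prop}\label{prop:compare}
  Let $g^0,\dots,g^N$ be isolating metrics. Suppose that, for $0\le i<N$,
  \[
    \YM_{g^{i+1}}(A)\le\YM_{g^i}(A)+\delta\qquad\text{whenever }\YM_{g^i}(A)\le E+2\delta .
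  \]
  Let $B\in K(g^0)$ preserve the given splitting. Then
  \[
    m^-(B)\le\max_{B'\in K(g^N)}m^+(B')+b+3 .
  \]
\end{prop}
\begin{proof}
  Put $m=m^-(B)$, and assume $m>0$. Let $\iota\in\mathscr G$ act by $1$ on $\ell$ and by $-1$ on $L$. Its fixed points in $\mathscr A$ are the connections preserving the splitting. An \emph{odd disc} is a continuous map $\Gamma$ from the closed unit ball $D^m\subset\R^m$ to the smooth connections in $\mathscr A$, with $\Gamma(-x)=\iota\Gamma(x)$. For every odd disc and every metric,
  \begin{equation}\label{eq:centre}
    \YM_g(\Gamma(0))\ge E_c(g).
  \end{equation}
  By (C), the flow takes odd discs to odd discs.

  We use the following consequence of the definition. If $g$ is isolating and $I$ is a compact subinterval of $[E-3\delta,E+3\delta]$ not containing $E_c(g)$, then $\|d_A^*F_A\|_{L^2}$ is bounded away from zero on $\YM_g^{-1}(I)$. So flow lines cross $I$ in uniformly bounded time.

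  \step{1} \emph{Transporting a disc.}
  We claim that for each $i$ there is an odd disc with
  \begin{equation}\label{eq:disc}
    \max_{D^m}\YM_{g^i}\circ\Gamma\le E+2\delta,\qquad \max_{\partial D^m}\YM_{g^i}\circ\Gamma\le E-2\delta .
  \end{equation}
  For $i=0$, take a small ball centred at $B$ in the negative space of $J_B$. By \eqref{eq:hessian}, the energy is at most $E_c(g^0)$ on this ball and strictly less on its boundary. Flowing for long enough gives \eqref{eq:disc}.

  If \eqref{eq:disc} holds for $g^i$, then the two maxima for $g^{i+1}$ are at most $E+3\delta$ and $E-\delta$. The intervals $[E+2\delta,E+3\delta]$ and $[E-2\delta,E-\delta]$ do not contain $E_c(g^{i+1})$. So the flow of $g^{i+1}$ restores \eqref{eq:disc}.

  From now on, write $g=g^N$, $K=K(g)$, $E_*=E_c(g)$ and $m_*=\max_Km^+$.

  \step{2} \emph{A neighbourhood of $K$.}
  Apply the tubular neighbourhood theorem to $K/\mathscr G_0$. Every connection $A$ in a small $\mathscr G$-invariant neighbourhood $\mathscr N$ of $K$ is uniquely of the form
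  \[
    A=B'+a,\qquad B'\in K,
  \]
  where $a$ is small, $d_{B'}^*a=0$, and $a_0$ is orthogonal to the harmonic forms. The components $a_0,a_1$ refer to the splitting of $B'$. The pair $(B',a)$ depends continuously and equivariantly on $A$. Put
  \[
    v(A)=\max(1-J_{B'},0)\,a_1 ,
  \]
  using the functional calculus. This is also continuous and equivariant in $A$.

  If $v(A)=0$, then $\langle J_{B'}a_1,a_1\rangle\ge\|a_1\|_{L^2}^2$. By G\aa rding's inequality and Hodge theory, the quadratic terms in \eqref{eq:hessian} are then at least $C^{-1}\|a\|_{W^{1,2}}^2$. The constants are uniform because $K/\mathscr G$ is compact. So, if $\mathscr N$ is small enough,
  \begin{equation}\label{eq:link}
    A\in\mathscr N,\quad\YM_g(A)<E_*\qquad\Longrightarrow\qquad v(A)\ne0 .
  \end{equation}

  Let $Z$ be the quotient by $\mathscr G_0$ of the set of pairs $(B',v)$, where $B'\in K$ and $v$ has unit $L^2$ norm and lies in the sum of the eigenspaces of $J_{B'}$ with eigenvalue at most $1$. Locally over $K/\mathscr G_0$, these spaces lie in spectral subbundles of rank at most $m_*$. Hence $Z$ is compact and metrizable, with covering dimension at most $b+m_*+2$.

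  The group $\mathscr G/\mathscr G_0=\SO(3)$ acts freely on $Z$. Indeed, the stabilizer of $B'$ commutes with its non-zero curvature. It therefore consists of rotations of the plane bundle, and the non-trivial ones fix no $v\neq0$. In particular, $\iota$ acts freely on $Z$.

  \step{3} \emph{There is $\varepsilon>0$ such that every flow line $A(t)$ whose energy stays in $[E_*-\varepsilon,E_*+\varepsilon]$ for $0\le t\le2$ has $A(2)\in\mathscr N$.}
  Otherwise, there are flow lines $A_j(t)$ with $A_j(2)\notin\mathscr N$ whose energies tend to $E_*$ uniformly on $[0,2]$. Then $\int_0^2\|d^*F_j\|_{L^2}^2\,dt\to0$. So there are $t_j\in[0,1]$ such that $A_j(t_j)$ is a Palais--Smale sequence at level $E_*$.

  Since $g$ is isolating, a subsequence converges strongly. Thus there is $\rho>0$ such that $A_j(t_j)$ has energy less than $\varepsilon_0/2$ on all balls of radius $2\rho$. For a cut-off function $\psi$,
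  \[
    \frac{d}{dt}\int\psi^2|F_j|^2\le C\int\psi\,|d\psi|\,|F_j|\,|d^*F_j| .
  \]
  So for large $j$, the energy on balls of radius $\rho$ stays below $\varepsilon_0$ during $[1,2]$. By (C) and (A), a subsequence of $A_j(2)$ converges smoothly, modulo gauge, to a Yang--Mills connection on $P$ of energy $E_*$. This connection lies in $K$, because $g$ is isolating. That contradicts $A_j(2)\notin\mathscr N$.

  \step{4} \emph{Conclusion.}
  We may assume $\varepsilon<\delta$. Flow the disc of Step 1 until its energy is at most $E_*+\varepsilon$. Then flow it for two more units of time, and call the result $\Gamma$. Let
  \[
    \Omega=\{x\in D^m:\YM_g(\Gamma(x))>E_*-\varepsilon\}.
  \]
  By \eqref{eq:centre} and \eqref{eq:disc}, this is a symmetric open neighbourhood of $0$ whose closure lies in the interior of $D^m$.

  For $x\in\partial\Omega$, the energy of $\Gamma(x)$ is $E_*-\varepsilon$, and $\Gamma(x)\in\mathscr N$ by Step 3. By \eqref{eq:link}, the map $A\mapsto(B',v(A)/\|v(A)\|_{L^2})$ gives a $\Z_2$-equivariant map $\partial\Omega\to Z$.

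  The double cover $Z\to Z/\iota$ is classified by a map to $\mathbb{RP}^{d}$, where $d=b+m_*+2$. So $Z$ maps equivariantly to $S^d$, and we obtain an odd map $\partial\Omega\to S^d$. The Borsuk--Ulam theorem gives $m\le d+1$.
\end{proof}

\subsection{Existence}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
  Suppose that the conclusion fails for some $n$. Let $\mathscr U$, $\mathscr D$ and $e_1,\dots,e_q$ be given by Proposition~\ref{prop:C1}.

  \step{1} \emph{Choice of a metric.}
  Let $\mathcal F$ be the countable family consisting of the $e_i$ and of the functions $E_{c'}$, for all real line bundles $\ell'$ and all $c'\in\Lambda_{\ell'}$. It includes $E_0=0$. Since $E_{c'}$ is quadratic in $c'$, the linear span of $\mathcal F$ is finite-dimensional. Put
  \[
    V(g)=\operatorname{span}\{df(g):f\in\mathcal F\}.
  \]
  Shrink $\mathscr U$ so that it lies in the open and dense set of Proposition~\ref{prop:independent}. Then shrink it around a point where $\dim V$ is largest. After this, there are $f_1,\dots,f_k\in\mathcal F$ whose differentials form a basis of $V(g)$ for every $g\in\mathscr U$.

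  For $f,f'\in\mathcal F$ and $s\in\mathcal S$, the set $\{f'=f+s\}$ is closed in $\mathscr U$. By Corollary~\ref{cor:S}, there are countably many such sets. Choose $g_0\in\mathscr U$ outside all their boundaries. Then
  \begin{equation}\label{eq:generic}
    f'(g_0)=f(g_0)+s\qquad\Longrightarrow\qquad f'=f+s\ \text{ near }g_0 .
  \end{equation}

  \step{2} \emph{Choice of a path.}
  By Proposition~\ref{prop:independent}, there is $\chi$ with $d\mathcal W_\chi(g_0)\notin V(g_0)$. So there is a tensor $h$ annihilated by $V(g_0)$ with $d\mathcal W_\chi(g_0)(h)\neq0$. Choose $h_1,\dots,h_k$ dual to $df_1(g_0),\dots,df_k(g_0)$, and apply the implicit function theorem on $g_0+\operatorname{span}(h,h_1,\dots,h_k)$.

  We obtain a $C^1$ path in $\mathscr U$ through $g_0$, with tangent $h$, on which $f_1,\dots,f_k$ are constant. Every $f\in\mathcal F$ has its differential in the span of the $df_i$, so it is also constant on the path. Hence there is a compact path $\gamma\subset\mathscr U$ from $g_0$ to a metric $g_1$ such that
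  \begin{equation}\label{eq:path}
    \text{every }f\in\mathcal F\text{ is constant on }\gamma,\qquad\mathcal W_\chi(g_0)\ne\mathcal W_\chi(g_1).
  \end{equation}

  In particular, the $L^2$ inner product on $H^2(M;\ell)$ is constant on $\gamma$. Together with the intersection form, it determines the action of the Hodge star on cohomology. So the classes $\xi^\pm=[\omega_\xi^\pm]$ are constant on $\gamma$.

  \step{3} \emph{Choice of bundles.}
  Fix $\lambda>0$ such that $\lambda|\omega_\xi^-|/|\omega_\xi^+|\notin\Sigma$ almost everywhere, both for $g_0$ and for $g_1$. This excludes only countably many $\lambda$. Put $\zeta=\xi^++\lambda\xi^-$. At each metric on $\gamma$, its harmonic representative is $\omega_\xi^++\lambda\omega_\xi^-$.

  Adding twice an integral class to the Euler class of $L$ does not change $w_2(\ell\oplus L)$. So there are bundles $P_j$ with $w_2(P_j)=w$ and splittings $\ad P_j=\ell\oplus L_j$ whose classes satisfy $c_j/j\to\zeta$. By \eqref{eq:dE},
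  \[
    j^{-2}\,dE_{c_j}(g_0)\to dE_\zeta(g_0)\ne0 .
  \]
  Thus, for large $j$, the differential $dE_{c_j}(g_0)$ is different from $0$ and from every $de_i(g_0)$. Fix such a $j$, and write $P=P_j$, $c=c_j$ and $E=E_c(g_0)$.

  Suppose that $E=f(g_0)+s$ with $f\in\mathcal F$ and $s\in\mathcal S$. By \eqref{eq:generic}, $E_c=f+s$ near $g_0$. So $f$ is neither zero nor one of the $e_i$. Lemma~\ref{lem:separate} now gives
  \begin{equation}\label{eq:coincide}
    s=0,\qquad f=E_{c'}\text{ with }c'\in\Lambda_\ell,\qquad\text{and }c'=\pm c\text{ if }(c')^2=c^2 .
  \end{equation}

  \step{4} \emph{There is $\delta>0$ such that all metrics in $\mathscr D$ near $\gamma$ are isolating.}
  On a small neighbourhood of $\gamma$, the $L^2$ norms on cohomology are uniformly equivalent. So only a finite subfamily $\mathcal F_0\subset\mathcal F$ takes values at most $E+1$ there. By Corollary~\ref{cor:S} and \eqref{eq:coincide}, $E$ is not an accumulation point of $f(g_0)+\mathcal S$ for any $f\in\mathcal F_0$. Choose $\delta\in(0,\frac14)$ so that, for $f\in\mathcal F_0$ and $s\in\mathcal S$,
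  \[
    |f(g_0)+s-E|\le4\delta\qquad\Longrightarrow\qquad f(g_0)+s=E .
  \]
  By \eqref{eq:path}, there is a smaller neighbourhood $\mathscr V$ of $\gamma$ on which $|f-f(g_0)|<\delta$ for all $f\in\mathcal F_0$. This includes $f=E_c$.

  Let $g\in\mathscr V\cap\mathscr D$, and consider a Palais--Smale sequence on $P$ at a level in $[E-3\delta,E+3\delta]$. Let $A_\infty$ be given by Lemma~\ref{lem:PS}. It is essential, an instanton, or abelian, and its bundle has $w_2=w$. Accordingly, the level has the form $f(g)+s$ with $s\in\mathcal S$, where $f$ is one of the $e_i$, or zero, or some $E_{c'}$. In the instanton case, we have included the energy of $A_\infty$ in $s$.

  Then $f\in\mathcal F_0$, and the choice of $\delta$ gives $f(g_0)+s=E$. By \eqref{eq:coincide}, $A_\infty$ is abelian with line bundle $\ell$, and $s=0$. So a subsequence converges strongly, and $A_\infty$ lives on $P$. Hence $(c')^2=p_1(P)=c^2$, which gives $c'=\pm c$. Thus $A_\infty\in K(g)$, and $g$ is isolating.

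  \step{5} \emph{The contradiction.}
  Since $\gamma$ is compact and $\mathscr D$ is dense, we can choose a chain $g^0,\dots,g^N$ in $\mathscr V\cap\mathscr D$ that runs along $\gamma$, with ends as close as we like to $g_0$ and $g_1$. By \eqref{eq:taylor}, it satisfies the hypothesis of Proposition~\ref{prop:compare} if consecutive metrics are close enough.

  Do this for every large $j$. We obtain metrics $g_j'\to g_0$ and $g_j''\to g_1$, and abelian Yang--Mills connections $B_j'$ and $B_j''$ for them, both of class $\pm c_j$, such that
  \[
    m^-(B_j')\le m^+(B_j'')+b+3 .
  \]
  Divide by $j^2$ and apply Proposition~\ref{prop:weyl}. This gives
  \[
    \int_M\Phi(|\omega_\xi^+|,\lambda|\omega_\xi^-|)\dvol\,\Big|_{g_0}\le\int_M\Phi(|\omega_\xi^+|,\lambda|\omega_\xi^-|)\dvol\,\Big|_{g_1}.
  \]
  Running the chains in the opposite direction gives the reverse inequality. So equality holds for all but countably many $\lambda$. Multiplying by $\chi(\lambda)$ and integrating, we get $\mathcal W_\chi(g_0)=\mathcal W_\chi(g_1)$. This contradicts \eqref{eq:path}.
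\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:GSW}]
  Take $\ell$ trivial in Theorem~\ref{thm:general}, and intersect the open and dense sets over all $n$. For $w=0$, the bundles and connections lift to $\SU(2)$. A connection with holonomy algebra $\mathfrak{su}(2)$ has holonomy group $\SU(2)$. This proves Theorem~\ref{thm:main}.

  For the corollary, use $w=0$ and $w=w_2(M)$. The terms of \eqref{eq:GSW} that involve $\sigma$ are at least quadratic in it. So $(A,0)$ is a critical point whenever $A$ is Yang--Mills. For $\sigma=0$, the first-order equations say that $F_A$, or one of its halves, vanishes. This fails if $A$ is essential.
\end{proof}

\end{document}
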